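\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sb}{\mathbb S}
\newcommand{\dif}{\mathrm d}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\bB}{\mathbf B}
\newcommand{\bH}{\mathbf H}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bM}{\mathbf M}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\bc}{\mathbf c}
\newcommand{\blambda}{\boldsymbol\lambda}
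\newcommand{\ZZ}{\mathscr Z}
\newcommand{\LL}{\mathscr L}
\newcommand{\MM}{\mathscr M}
\newcommand{\FF}{\mathscr F}
\newcommand{\VV}{\mathscr V}
\newcommand{\EE}{\mathscr E}
\newcommand{\Hess}{\nabla^2\Theta}
\newcommand{\negsign}{\mathsf n}
\newcommand{\fp}{\operatorname{f.p.}\!}

\begin{document}

\title{Spectral stability of periodic waves of arbitrary amplitude in Euler--Korteweg systems and nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hessian matrix of the action integral of a periodic traveling wave is known to carry information on two kinds of perturbations, the co-periodic ones and the slowly modulated ones. Spectral stability with respect to localized perturbations involves all Floquet exponents and all frequencies, and has been established mostly for integrable equations and for waves of small amplitude. Here it is proved, for a class of Hamiltonian systems that contains the Euler--Korteweg equations with general pressure and capillarity, that a wave of any amplitude is spectrally stable on the whole line as soon as its action Hessian is nonnegative on one plane of an explicit one-parameter family. As a consequence, all periodic traveling waves of the defocusing Schr\"odinger equation with nonlinearity $|\psi|^{2\sigma}\psi$, $\sigma\geq1$, are spectrally stable, and so are all periodic waves of a large class of capillary fluids. Nondegenerate waves are sorted into three classes according to their action Hessian. The first consists of unstable waves and the second of stable waves. The third contains waves that are co-periodically stable, have strictly hyperbolic modulated equations, and are nevertheless unstable by period doubling. The proofs rely on a reduction of the spectral problem to a string equation with a matrix-valued mass that is positive except at the two ends.
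\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{BMR,BMR2}, Benzoni-Gavage, Mietka and Rodrigues studied the periodic traveling waves of a class of Hamiltonian systems containing the Euler--Korteweg equations for capillary fluids, and thereby the nonlinear Schr\"odinger equations. These waves depend on four parameters. Their abbreviated action $\Theta$ is a function of these parameters given by a single quadrature, and the negative signature $\negsign(\Hess)$ of its Hessian matrix yields a pseudo-alternative. A nondegenerate wave is orbitally stable under perturbations of the same period if $\negsign(\Hess)=2$, and it is spectrally unstable if $\negsign(\Hess)$ is odd. In \cite{BMR2} the signature is computed in the harmonic and soliton limits. The same matrix determines Whitham's modulated equations \cite{BNR1,BMR3}, whose characteristic speeds must be real for the wave to be spectrally stable \cite{BNR2}.

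With regard to \emph{localized} perturbations, all of these criteria are necessary conditions only. The spectrum on the line is a union over Floquet exponents. The co-periodic theory sees a single exponent, and modulation theory sees a neighborhood of the origin. For every nonzero exponent the energy has two negative directions, so that it is of no use as a Lyapunov functional, and nothing seems to prevent eigenvalues of opposite Krein signatures from colliding away from the origin. Our main purpose is to show that a condition on $\Hess$ alone does prevent it.

\bigskip

To be more specific, the parameter space is ruled by a family of planes, one for each affine function $\ell$ of the density. We prove in Theorem~\ref{thm:crit} that \emph{if $\Hess$ is nonnegative on the plane associated with some $\ell$ that does not vanish on the range of the wave, then the whole spectrum is purely imaginary}. There is no restriction on the amplitude, the period or the nonlinearities.

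This condition turns out to follow from convexity properties of the nonlinearities (Theorem~\ref{thm:convex}). In particular, \emph{every periodic traveling wave of
$$i\partial_t\psi+\tfrac12\partial_x^2\psi=|\psi|^{2\sigma}\psi\,,\qquad\sigma\geq1\,,$$
is spectrally stable on the line} (Corollary~\ref{cor:nls}).

We also compare the new sufficient condition with the known necessary ones (Theorem~\ref{thm:class}). We first close the gap in the pseudo-alternative, by showing that $\negsign(\Hess)$ is at least two and that the value four implies instability. The nondegenerate waves that pass both the co-periodic test and the modulational test then fall into two classes, distinguished by one sign. One of them is exactly the class covered by the sufficient condition. In the other one we exhibit waves that are unstable by period doubling (Proposition~\ref{prop:ex}). Thus the two classical tests do not imply spectral stability by themselves, but they do when that sign is right.

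\bigskip

Let us place these results in the literature. For the cubic equation, $\sigma=1$, the stability of all periodic waves was proved by Bottman, Deconinck and Nivala \cite{BDN} by means of the Lax pair; see also \cite{GP}, which uses a higher conserved quantity. Waves of small amplitude were dealt with by Gallay and H\u ar\u agu\c s \cite{GH} in the cubic case, and by Audiard, Rodrigues and Sun \cite{ARS} for the generalized Korteweg--de Vries equations. For Schr\"odinger equations with general nonlinearities, co-periodic and low-frequency criteria are found in the works of Leisman, Bronski, Johnson and Marangell \cite{LBJM} and of Audiard and Rodrigues \cite{AR}, in the line of \cite{BJ,BNR2}. Among recent contributions, Courant \cite{Courant} proved the instability of long two-pulse waves, and Bukieda and de Rijk \cite{BdR} the nonlinear stability of cnoidal waves of the Korteweg--de Vries equation under localized perturbations. We are not aware of an earlier proof of spectral stability on the line, at arbitrary amplitude, for a non-integrable Schr\"odinger or Euler--Korteweg equation.

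\bigskip

The proof goes as follows. On half a period the density is monotone and can serve as the independent variable. The spectral problem then becomes $\bY''=z\bJ\MM\bY$, where $\bY$ has two components, $\bJ$ is the symplectic matrix and $\MM$ is a symmetric matrix. This is a matrix version of the string equation \cite{KK}. The mass $\MM$ is positive inside the interval, but its singularities at the turning points act as two negative point masses. Its moments of order at most two are, up to a factor, the entries of $\Hess$, and our condition says that, in a suitable projective coordinate, \emph{the total mass is negative}.

As usual in Krein's theory \cite{HK,KM}, it suffices to find for each Floquet exponent two imaginary eigenvalues of nonpositive energy. We obtain them by increasing the interior mass from zero. This continuation could only break down at a singular point of the real dispersion relation, where an eigenfunction would have zero energy and zero flux. The key point, Lemma~\ref{lem:key}, is that there is no such eigenfunction. Its real and imaginary parts would span a plane isotropic for $\MM$. Cutting it at a well-chosen point and reflecting one piece would give a second isotropic plane, with the opposite orientation, and a negative total mass allows only one orientation.

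We do not address nonlinear stability under localized perturbations. Nor do we decide which waves of the remaining class are stable, or whether Corollary~\ref{cor:nls} extends to $0<\sigma<1$.

\bigskip

The framework and the statements are given in Section~\ref{s:frame}. The string equation is derived in Section~\ref{s:string} and analyzed in Section~\ref{s:core}. The stability and instability results are proved in Section~\ref{s:proofs}, except for two independent arguments that are postponed to the Appendix.

\section{Framework and main results}\label{s:frame}

\subsection{A class of Hamiltonian systems}

We work with the two-component systems of \cite{BMR,BMR2}, namely
\begin{equation}\label{eq:pde}
\partial_t\bU=\partial_x\big(\bB\,\delta\mathcal H[\bU]\big)\,,\qquad
\bU=\begin{pmatrix}v\\u\end{pmatrix},\qquad
\bB=\begin{pmatrix}0&b\\b&0\end{pmatrix},
\end{equation}
where $\delta$ is the variational gradient and
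$$\mathcal H=f(v)+\tfrac12\tau(v)u^2+\tfrac12\kappa(v)v_x^2\,.$$

\begin{assumption}\label{as:ham}
The functions $f$, $\tau$, $\kappa$ are smooth on an open interval, $\tau$ and $\kappa$ are positive, and $b\neq0$.
\end{assumption}

The Euler--Korteweg system corresponds to $\tau=1$, $b=1$ in mass Lagrangian coordinates, and to $\tau(v)=v$, $b=-1$ in Eulerian coordinates. In the latter case, the choice $\kappa(v)=1/(4v)$ gives the equation
\begin{equation}\label{eq:nls}
i\partial_t\psi+\tfrac12\partial_x^2\psi=f'(|\psi|^2)\psi
\end{equation}
in the variables $v=|\psi|^2$, $u=\partial_x\arg\psi$. The spectra considered below are symmetric with respect to the origin. We may therefore rescale time, and possibly reverse it, so that $b=1$. We do so from now on.

\subsection{Periodic waves and their action}

The profile of a wave of speed $c$ satisfies $\delta(\mathcal H+c\,uv)+\blambda=0$ for some $\blambda=(\lambda_1,\lambda_2)$. With one more constant of integration $\mu$ this gives
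$$u=g(v):=-\frac{cv+\lambda_2}{\tau(v)}\,,\qquad
\tfrac12\kappa(v)v_x^2=\ZZ(v):=\mu+\lambda_1v+f(v)-\frac{(cv+\lambda_2)^2}{2\tau(v)}\,.$$

\begin{assumption}\label{as:wave}
The function $\ZZ$ is positive between two simple zeros $v_2<v_3$, and the wave is the corresponding periodic solution. Its period is denoted by $\Xi$, and it is normalized by $v(0)=v_2$, so that it is even and $v(\Xi/2)=v_3$.
\end{assumption}

Both assumptions are in force throughout. The action and its gradient with respect to $(\mu,\lambda_1,\lambda_2,c)$ are
\begin{equation}\label{eq:action}
\Theta=2\int_{v_2}^{v_3}\sqrt{2\kappa\ZZ}\,\dif v\,,\qquad
\nabla\Theta=\int_0^\Xi(1,v,u,uv)\,\dif x\,.
\end{equation}

\begin{notation}\label{not:X}
A vector $\bX=(\dot\mu,\dot\lambda_1,\dot\lambda_2,\dot c)$ is identified with the affine map
$$\bX(v)=\big(\dot\mu+v\dot\lambda_1\,,\ \dot\lambda_2+v\dot c\big)\,.$$
The symmetric matrix $\Sb$, of signature $(2,2)$, is that of \cite{BMR2}. It is defined by
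$$\bX\cdot\Sb\bX=2(\dot\lambda_1\dot\lambda_2-\dot\mu\,\dot c)=-2\det(\bX,\bX')\,.$$
Its isotropic vectors are the products $\ell\be$ of a scalar affine function $\ell$ and a constant vector $\be\in\R^2$. For $\ell(v)=\alpha+\beta v$ we denote by $\bH_\ell$ the matrix of the form $\be\mapsto(\ell\be)\cdot\Hess\,(\ell\be)$, that is,
$$\bH_\ell=\begin{pmatrix}D_1^2\Theta&D_1D_2\Theta\\D_1D_2\Theta&D_2^2\Theta\end{pmatrix},\qquad
D_1=\alpha\partial_\mu+\beta\partial_{\lambda_1}\,,\quad D_2=\alpha\partial_{\lambda_2}+\beta\partial_c\,.$$
\end{notation}

When $\Hess$ is nonsingular, the characteristic speeds of the modulated equations are $c+\Xi/a$, where $a$ runs over the eigenvalues of $\Sb^{-1}\Hess$; see \cite{BNR1,BMR3}. These equations are thus \emph{strictly hyperbolic} when the eigenvalues are real and simple.

Let $\LL=\delta^2(\mathcal H+c\,uv)$ be the second variation at the profile. In the frame of the wave the spectral problem reads
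\begin{equation}\label{eq:spec}
z\bV=\bB\partial_x\LL\bV\,.
\end{equation}
By Floquet theory \cite{Gardner}, $z$ is in the spectrum of $\bB\partial_x\LL$ on $H^1(\R)\times L^2(\R)$ if and only if \eqref{eq:spec} has a nontrivial solution such that
\begin{equation}\label{eq:floquet}
\bV(x+\Xi)=e^{2i\theta}\,\bV(x)
\end{equation}
for some $\theta\in\R$. The wave is \emph{spectrally stable} if this spectrum lies in $i\R$. This includes spectral stability under perturbations whose period is any multiple of $\Xi$.

We shall use the following result of \cite{BMR}, in the form given in \cite[Theorem~1]{BMR2}. Orbital stability is conditional there, in that it holds as long as the solution exists.

\begin{theorem}[Benzoni-Gavage, Mietka, Rodrigues]\label{thm:bmr}
Assume that $\partial_\mu^2\Theta\neq0$ and $\det\Hess\neq0$. If $\negsign(\Hess)=2$, the wave is conditionally orbitally stable under co-periodic perturbations. If $\negsign(\Hess)$ is odd, \eqref{eq:spec} has a nontrivial co-periodic solution with $\operatorname{Re}z>0$.
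\end{theorem}

\subsection{Main statements}

\begin{theorem}\label{thm:crit}
Assume that there is an affine function $\ell$, positive on $[v_2,v_3]$, such that $\bH_\ell$ is positive semidefinite. Then the wave is spectrally stable.

If $\bH_\ell$ is positive definite, then in addition $\Hess$ is nonsingular, $\negsign(\Hess)=2$, and the modulated equations are strictly hyperbolic.
\end{theorem}

The next statement tells how far this condition is from being necessary.

\begin{theorem}\label{thm:class}
For all waves $\negsign(\Hess)\geq2$. Assume that $\partial_\mu^2\Theta\neq0$, that $\det\Hess\neq0$, and that the eigenvalues of $\Sb^{-1}\Hess$ are simple.
\begin{itemize}
\item[\rm(a)] If $\negsign(\Hess)>2$, or if one of these eigenvalues is not real, the wave is spectrally unstable. In the former case there is an unstable co-periodic mode.
\end{itemize}
Otherwise the eigenvalues can be ordered as $a_1<a_2<0<a_3<a_4$, and there are only two possibilities for the signs of the form $\Hess$ on the corresponding eigenvectors.
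\begin{itemize}
\item[\rm(b)] The signs are $(+,-,-,+)$. Then $\bH_\ell$ is positive definite for some $\ell$ that is positive on $[v_2,v_3]$, and the wave is spectrally stable.
\item[\rm(c)] The signs are $(-,+,+,-)$. Then no $\bH_\ell$ with $\ell\neq0$ is positive semidefinite, and $\bH_{v-v_*}$ is negative definite for some $v_*\in(v_2,v_3)$.
\end{itemize}
\end{theorem}

In particular, if $(\partial_{\lambda_1}-v_*\partial_\mu)^2\Theta\geq0$ for all $v_*\in(v_2,v_3)$, case (c) is excluded, and the condition of Theorem~\ref{thm:crit} is necessary and sufficient for the spectral stability of a nondegenerate wave. In general, case (c) cannot be added to the stable class.

\begin{proposition}\label{prop:ex}
There are Euler--Korteweg systems with periodic waves of type {\rm(c)} for which \eqref{eq:spec} has a nontrivial solution with $z>0$ and $\bV(x+\Xi)=-\bV(x)$.
\end{proposition}

For many equations the criterion can be checked for all waves at once.

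\begin{theorem}\label{thm:convex}
Assume that on $[v_2,v_3]$ the function $\tau$ is affine, $f$ is convex, $(\tau f)''''\geq0$, and $1/(\tau\kappa)$ is concave. Then the wave is spectrally stable.
\end{theorem}

This applies for instance to all periodic waves of the Lagrangian Euler--Korteweg system with constant $\kappa$ and pressure $-f'(v)=v^{-\gamma}$, $\gamma>0$, and to those of the Eulerian system with $f(v)=v^\gamma$, $\gamma\geq2$, and $\kappa(v)=v^{-\beta}$, $1\leq\beta\leq2$. It also applies to \eqref{eq:nls} with any sum of defocusing powers that are at least cubic. For pure powers we have the following.

\begin{corollary}\label{cor:nls}
Let $f'(v)=v^\sigma$ with $\sigma\geq1$, and let $\psi=e^{i\omega_0t}\psi_0(x-ct)$ be a solution of \eqref{eq:nls} such that $|\psi_0|$ is periodic and not constant. Then the linearization of \eqref{eq:nls} about $\psi$ has purely imaginary spectrum in $L^2(\R)$. If $\psi_0$ does not vanish, the wave is moreover conditionally orbitally stable under co-periodic perturbations as a solution of \eqref{eq:pde}, and its modulated equations are strictly hyperbolic.
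\end{corollary}

\section{Derivation of a string equation}\label{s:string}

\subsection{The action Hessian as a finite part}

On $(0,\Xi/2)$ the function $p:=v_x$ is positive. We use $v$ as the independent variable, and primes stand for $\dif/\dif v$.

\begin{notation}
We set $\Pi(v):=(v-v_2)(v_3-v)$ and
\begin{equation}\label{eq:M}
\bJ:=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
\bn:=\begin{pmatrix}1\\g\end{pmatrix},\qquad
\bt:=\begin{pmatrix}0\\1\end{pmatrix},\qquad
M:=\frac{\bn\otimes\bn}{\kappa p^3}+\frac{\bt\otimes\bt}{\tau p}\,.
\end{equation}
Note that $M$ is positive definite, and that $\det(\mathbf a,\bJ\mathbf b)=-\mathbf a\cdot\mathbf b$ for all vectors $\mathbf a$, $\mathbf b$.
\end{notation}

The quotient $p/\Pi^{1/2}$ is smooth and positive on $[v_2,v_3]$. If $F$ is smooth, the integral of $F\,\Pi^{-3/2}$ over $[v_2+\epsilon,v_3-\epsilon]$ has the form $C\epsilon^{-1/2}+C'+o(1)$. The number $C'$ is Hadamard's finite part, denoted by $\fp\int$. With the analogous definition for one singular end, we put
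$$w(v):=\fp\int_{v_2}^v\frac{\dif v}{\kappa p^3}\,,\qquad w_*:=\fp\int_{v_2}^{v_3}\frac{\dif v}{\kappa p^3}\,.$$
The function $w$ is integrable and increases from $-\infty$ to $+\infty$. The product $pw$ is a smooth function of $v$ up to $v_2$, and $p(w-w_*)$ is a smooth function of $v$ up to $v_3$. Integration by parts gives
\begin{equation}\label{eq:parts}
\fp\int_{v_2}^{v_3}\frac{F\,\dif v}{\kappa p^3}=w_*F(v_3)-\int_{v_2}^{v_3}wF'\,\dif v\,.
\end{equation}

With a smooth function $\tilde v$ of $x$ we associate
\begin{equation}\label{eq:heta}
h:=\kappa\,(p\tilde v_x-p_x\tilde v)\,,\qquad\eta:=\tilde v/p-wh\,.
\end{equation}
These are the coordinates of $(\tilde v,\tilde v_x)$ in the basis $(pw,(pw)_x)$, $(p,p_x)$, which is regular on $[0,\Xi/2]$. Since $(\tilde v/p)'=h/(\kappa p^3)$, we have
\begin{equation}\label{eq:eta}
\eta'=-wh'\,,\qquad\eta=\tilde v_x/p_x\ \text{ at }x=0\,,\qquad\eta+w_*h=\tilde v_x/p_x\ \text{ at }x=\Xi/2\,.
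\end{equation}

\begin{proposition}\label{prop:hess}
For all affine maps $\bX$,
\begin{equation}\label{eq:hess}
\bX\cdot\Hess\,\bX=-2\,\fp\int_{v_2}^{v_3}\bX(v)\cdot M(v)\bX(v)\,\dif v\,.
\end{equation}
\end{proposition}

\begin{proof}
Move the parameters along a line of direction $\bX$, and let $\tilde v$ and $\dot\Xi$ be the derivatives of the profile and of the period. The first two derivatives of $\ZZ$ along this line are $\bn\cdot\bX$ and $-(\bt\cdot\bX)^2/\tau$. Differentiating $\kappa v_x^2=2\ZZ$ we find that $h=\bn\cdot\bX$ in \eqref{eq:heta}. Differentiating $v_x(0)=v_x(\Xi/2)=0$ and using \eqref{eq:eta} we find $\eta(v_2)=0$ and $(\eta+w_*h)(v_3)=-\dot\Xi/2$. By \eqref{eq:action}, $\bX\cdot\nabla\Theta=2\int_0^{\Xi/2}h\,\dif x$. Hence
$$\bX\cdot\Hess\,\bX=2\int_{v_2}^{v_3}\Big(h'\,(wh+\eta)-\frac{(\bt\cdot\bX)^2}{\tau p}\Big)\dif v+h(v_3)\,\dot\Xi\,.$$
As $\int h'\eta=(h\eta)(v_3)+\int whh'$, the terms involving $h$ add up to $2\int w\,(h^2)'-2w_*h(v_3)^2$. We conclude by \eqref{eq:parts}.
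\end{proof}

Formula \eqref{eq:hess} has three immediate consequences. First, $\partial_{\lambda_1}\partial_{\lambda_2}\Theta=\partial_\mu\partial_c\Theta$, that is,
\begin{equation}\label{eq:trace}
\operatorname{tr}(\Sb^{-1}\Hess)=0\,.
\end{equation}
Secondly, on the plane of those $\bX$ for which $\bn\cdot\bX$ vanishes at $v_2$ and $v_3$, the integral converges and is positive. Thus
\begin{equation}\label{eq:n2}
\negsign(\Hess)\geq2\,.
\end{equation}
Thirdly, the moments $\bM(P):=\fp\int PM\,\dif v$, defined for polynomials $P$ of degree at most two, satisfy $\bH_\ell=-2\bM(\ell^2)$ and
\begin{equation}\label{eq:pos}
\be\cdot\bM(P)\be>0\quad\text{if $\be\neq0$, $P>0$ inside the interval, and $P\,\bn\cdot\be=0$ at both ends.}
\end{equation}
The next lemma uses only this last property. It will be applied both to the wave and to its approximations.

\begin{lemma}\label{lem:quartic}
Consider a compact interval, a nonzero vector $\bn$ at each end, and a linear map $P\mapsto\bM(P)$ with values in symmetric $2\times2$ matrices that satisfies \eqref{eq:pos}. Let $\mathbb M$ be the symmetric $4\times4$ matrix such that $(\ell\be)\cdot\mathbb M(\tilde\ell\tilde\be)=\be\cdot\bM(\ell\tilde\ell)\tilde\be$. If $\bM(\ell^2)$ is negative definite for some $\ell$ that is positive on the interval, then no real eigenvector of $\Sb^{-1}\mathbb M$ is isotropic for $\Sb$.
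\end{lemma}

\begin{proof}
Write $\ell=\ell_-+\ell_+$, where $\ell_-$ vanishes at the right end and $\ell_+$ at the left end. By \eqref{eq:pos}, $\bM(\ell_-\ell_+)>0$, so that $\bM((\ell_--\ell_+)^2)<0$. If $\be$ is orthogonal to $\bn$ at the left end, then $\be\cdot\bM(\ell_-^2)\be>0$. If $\be$ is orthogonal to $\bn$ at the right end, then $\be\cdot\bM(\ell^2-\ell_-^2)\be>0$, whence $\be\cdot\bM(\ell_-^2)\be<0$. Thus $\bM(\ell_-^2)$ is indefinite, and so is $\bM(\ell_+^2)$. The binary quartic form $\ell_0\mapsto\det\bM(\ell_0^2)$ therefore has alternating signs at $\ell_-+\ell_+$, $\ell_-$, $\ell_--\ell_+$, $\ell_+$, and its four roots are simple.

If $\ell_0\be$ were an eigenvector, $\mathbb M(\ell_0\be)$ would be orthogonal to all the $\ell_0\tilde\be$ and all the $\tilde\ell\be$, since $\Sb(\ell_0\be)$ is. Then $\bM(\ell_0^2)\be=0$ and $\be\cdot\bM(\ell_0\tilde\ell)\be=0$ for all $\tilde\ell$, and $\ell_0$ would be a multiple root.
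\end{proof}

\subsection{The spectral problem on half a period}

For $\bV=(\tilde v,\tilde u)$ write $\LL\bV=(k,y)$. Using $\tau'g+c=-\tau g'$ one finds
\begin{equation}\label{eq:L}
y=\tau\,(\tilde u-g'\tilde v)\,,\qquad k=L\tilde v-g'y\,,\qquad
\overline{\bV}\cdot\LL\bV=\overline{\tilde v}\,L\tilde v+|y|^2/\tau\,,
\end{equation}
where $L$ is the sum of $-\partial_x\kappa\partial_x$ and of an even periodic potential. Since $\LL\bU_x=0$ we have $Lp=0$, and thus $h_x=-pL\tilde v$ in \eqref{eq:heta}. Equation \eqref{eq:spec} reads $y_x=z\tilde v$, $k_x=z\tilde u$. For $z\neq0$, with $q:=z\eta$ and $\dif m:=\dif v/(\tau p)$, it is equivalent on $(0,\Xi/2)$ to
\begin{equation}\label{eq:sys}
y'=q+zwh\,,\qquad h'=-k-g'y\,,\qquad q'=-zwh'\,,\qquad\dif k=g'y'\,\dif v+zy\,\dif m\,.
\end{equation}
At $v_2$ we encode $(y,h,q,k)$ by the affine map with value $(h+gy,-y)$ and slope $(gq-k,-q)$ at that point. At $v_3$ we do the same with $q+zw_*h$ in place of $q$. We denote by $G(z)$ the $4\times4$ matrix that sends the first affine map to the second one.

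The reflection $\bV(x)\mapsto\bV(-x)$ changes $z$ into $-z$ in \eqref{eq:spec}. By \eqref{eq:eta} it preserves the data just defined at the turning points. Therefore, for $z\neq0$, problem \eqref{eq:spec}--\eqref{eq:floquet} has a nontrivial solution if and only if
\begin{equation}\label{eq:evans}
D(z,\theta):=\det\big(G(z)-e^{2i\theta}G(-z)\big)=0\,.
\end{equation}

The function $D(\cdot,\theta)$ does not vanish identically. Indeed, let $z>0$ and let $\bV$ solve \eqref{eq:spec}--\eqref{eq:floquet}. Since $\bB\partial_x$ is skew-adjoint, $\langle\LL\bV,\bV\rangle=0$ in $L^2(0,\Xi)$, so that $\|\tilde v_x\|+\|y\|\leq C\|\tilde v\|$ by \eqref{eq:L}. Then $z\|\tilde v\|^2\leq\|y\|\,\|\tilde v_x\|\leq C^2\|\tilde v\|^2$, which bounds $z$.

Keeping $g$ fixed, we can define $G$ and $D$ for any $w\in L^1$, any $w_*\in\R$, and any finite nonnegative measure $m$ on $[v_2,v_3]$. The use of $q$ rather than $y'$ is the familiar quasi-derivative device \cite{SS}.

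\begin{lemma}\label{lem:G}
{\rm(i)} The matrix $G$ is entire. It depends continuously, locally uniformly in $z$, on $w\in L^1$, on $w_*$, and on $m$ for the weak convergence of measures.

{\rm(ii)} Assume that $w$ has bounded variation, and extend it by $0$ on the left of $v_2$ and by $w_*$ on the right of $v_3$. Then the continuous solutions on $\R$ of
\begin{equation}\label{eq:string}
\bY''=z\,\bJ\MM\bY\,,\qquad\MM:=\bn\otimes\bn\,\dif w+\bt\otimes\bt\,\dif m\,,
\end{equation}
are affine on each side of $[v_2,v_3]$, and $G(z)$ sends the left part to the right part.

{\rm(iii)} We have $G(z)=I+z\,\Sb^{-1}\mathbb M+\mathcal O(z^2)$, where
$$\bX\cdot\mathbb M\bX=w_*(\bn\cdot\bX)^2(v_3)-\int w\,\big((\bn\cdot\bX)^2\big)'\dif v+\int(\bt\cdot\bX)^2\,\dif m\,.$$
For the wave itself, $\mathbb M=-\frac12\Hess$.
\end{lemma}

\begin{proof}
Replacing $k$ by $k-z\,m([v_2,v])\,y$ turns \eqref{eq:sys} into a linear differential system whose coefficients are polynomial in $z$ and depend continuously on the data in $L^1$. This gives (i).

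For (ii), set $\bY=(h+gy,-y)$, so that $h=\bn\cdot\bY$ and $y=-\bt\cdot\bY$. From \eqref{eq:sys} we get $\bY'=(gy'-k,-y')$ and $\dif y'=zh\,\dif w$. Hence $\dif\bY'=z\,(gh\,\dif w-y\,\dif m,\,-h\,\dif w)$, which is \eqref{eq:string}.

If $\bY''=\bJ\mathbf F$ for a compactly supported measure $\mathbf F$, and if $\bX$ is affine, the derivative of $\det(\bX,\bY')+\det(\bY,\bX')$ is $-\bX\cdot\mathbf F$. By integration,
\begin{equation}\label{eq:jump}
\bX\cdot\Sb\,(\bY_{\rm right}-\bY_{\rm left})=\int\bX\cdot\dif\mathbf F\,.
\end{equation}
This proves (iii) when $w$ has bounded variation, and the general case follows by density. The last assertion is Proposition~\ref{prop:hess}.
\end{proof}

\section{Strings of negative total mass}\label{s:core}

In this section $M$ is any continuous, symmetric, positive definite $2\times2$ matrix function of $\xi\in[0,1]$, $\bn_0$ and $\bn_1$ are vectors of $\R^2$, and primes stand for $\dif/\dif\xi$. We consider the matrix-valued measure
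$$\MM=M\,\dif\xi-\bn_0\otimes\bn_0\,\delta_0-\bn_1\otimes\bn_1\,\delta_1\,,$$
and we write $\MM(\bY,\tilde\bY)=\int\bY\cdot\dif\MM\,\tilde\bY$ and $\MM(\bY)=\MM(\bY,\bY)$.

\begin{assumption}\label{as:neg}
The matrix $\int_0^1M\,\dif\xi-\bn_0\otimes\bn_0-\bn_1\otimes\bn_1$ is negative definite.
\end{assumption}

This forces $\bn_0$ and $\bn_1$ to be independent, and it remains true if $M$ is replaced by $sM$ with $0\leq s\leq1$.

A zero of \eqref{eq:evans} amounts to a pair of solutions of $\bY_\pm''=\pm z\bJ\MM\bY_\pm$ such that $\bY_+=\bY_-$ on the left and $\bY_+=e^{2i\theta}\bY_-$ on the right. With $z=i\omega$ and $\bY_\pm=\bY_1\pm i\bY_2$, this reads
\begin{equation}\label{eq:bvp}
\left\{\begin{array}{l}
\bY_1''=-\omega\,\bJ\MM\bY_2\,,\qquad\bY_2''=\omega\,\bJ\MM\bY_1\,,\\[3pt]
\bY_2=0\ \text{ for }\xi\leq0\,,\qquad\bY_2\cos\theta=\bY_1\sin\theta\ \text{ for }\xi\geq1\,.
\end{array}\right.
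\end{equation}

\begin{theorem}\label{thm:string}
Under Assumption~\ref{as:neg}, for $\theta\in(0,\pi)$ and $\omega\in\C\setminus\R$, problem \eqref{eq:bvp} has only the trivial solution.
\end{theorem}

\subsection{Absence of isotropic solutions}

\begin{lemma}\label{lem:key}
Under Assumption~\ref{as:neg}, for $\theta\in(0,\pi)$ and $\omega\in\R\setminus\{0\}$, there is no nontrivial real solution of \eqref{eq:bvp} such that
\begin{equation}\label{eq:iso}
\MM(\bY_1)=\MM(\bY_2)=\MM(\bY_1,\bY_2)=0\,.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: isotropic planes are oriented.} For a piecewise continuous $\mathbf y:[0,1]\to\R^2$, let $\bc(\mathbf y)$ be the constant vector such that $\bn_j\cdot\bc(\mathbf y)=\bn_j\cdot\mathbf y(j)$ for $j=0,1$. Assume that $\MM(\mathbf y)=0$ and that $\mathbf y$ is not almost everywhere zero. Then $\bc=\bc(\mathbf y)$ is nonzero, because $M>0$. The point masses do not contribute to $\MM(\mathbf y-\bc)$, which is therefore nonnegative. Hence
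$$2\,\MM(\bc,\mathbf y)\leq\MM(\bc)<0\,.$$
Consequently, if $\mathbf y_1$, $\mathbf y_2$ are independent in $L^2(0,1)$ and span a plane on which $\MM$ vanishes, the matrix with entries $\MM(\bc(\mathbf y_i),\mathbf y_j)$ has a negative definite symmetric part. Its determinant is thus positive, that is,
\begin{equation}\label{eq:orient}
\det\big(\bc(\mathbf y_1),\bc(\mathbf y_2)\big)\,\det\Big(\int\dif\MM\,\mathbf y_1\,,\int\dif\MM\,\mathbf y_2\Big)>0\,.
\end{equation}

\emph{Step 2: choice of a cut.} Suppose that a nontrivial real solution satisfies \eqref{eq:iso}. The function $\bY_1+i\bY_2$ equals $\bX_0$ on the left and $e^{i\theta}\bX_1$ on the right, for real affine maps $\bX_0$, $\bX_1$. Multiplying it by $e^{i\alpha}$ preserves the differential equations and \eqref{eq:iso}. We keep the names $\bY_1$, $\bY_2$ for the new real and imaginary parts, so that with $\beta=\alpha+\theta$,
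$$\bY_1+i\bY_2=e^{i\alpha}\bX_0\ \text{ for }\xi\leq0\,,\qquad\bY_1+i\bY_2=e^{i\beta}\bX_1\ \text{ for }\xi\geq1\,.$$
The equations give, in the sense of measures,
\begin{align}
\det(\bY_2,\bY_2')'&=-\omega\,\bY_2\cdot\MM\bY_1\,,\label{eq:id1}\\
\det(\bY_1,\bY_2)''&=2\det(\bY_1',\bY_2')-\omega\,(\bY_1\cdot\MM\bY_1+\bY_2\cdot\MM\bY_2)\,.\label{eq:id2}
\end{align}
Integrating \eqref{eq:id1} over $\R$ with the choice $\alpha=-\theta$, we get $\det(\bX_0,\bX_0')=0$. Thus $\det(\bY_2,\bY_2')$ vanishes for $\xi<0$ whatever $\alpha$.

Both determinants in \eqref{eq:id2} vanish outside $[0,1]$. Integrating that identity we get $\int_0^1\det(\bY_1',\bY_2')\,\dif\xi=0$. So there is $\xi_*\in(0,1)$ at which $\bY_1'$ and $\bY_2'$ are collinear, and we may fix $\alpha$ in such a way that
$$\bY_2'(\xi_*)=0\,.$$
By \eqref{eq:id1}, the integral of $\bY_2\cdot\MM\bY_1$ over $[0,\xi_*]$ vanishes. By \eqref{eq:iso}, so does its integral over $[\xi_*,1]$.

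\emph{Step 3: reflection.} For $\epsilon=\pm1$, let $\mathbf y_1$ be equal to $\bY_1$ on $[0,\xi_*]$ and to $\epsilon\bY_1$ on $(\xi_*,1]$, and let $\mathbf y_2=\bY_2$. By Step 2, $\MM$ vanishes on their span for \emph{both} values of $\epsilon$. These functions are independent. Indeed, if $a\bY_1+a'\bY_2=0$ on $(0,\xi_*)$ with $(a,a')\neq0$, the equations give $a'\bY_1-a\bY_2=0$ there, and the solution is trivial. Since $\bY_2'(\xi_*)=0$, the equations also give
\begin{align*}
\omega\bJ\int\dif\MM\,\mathbf y_1&=\epsilon\sin\beta\ \bX_1'-\sin\alpha\ \bX_0'\,,\\
\omega\bJ\int\dif\MM\,\mathbf y_2&=-\cos\beta\ \bX_1'+\cos\alpha\ \bX_0'\,.
\end{align*}
Put $\Delta_\epsilon=\cos\alpha\sin\beta-\epsilon\sin\alpha\cos\beta$. The two determinants in \eqref{eq:orient} are respectively
$$\frac{(\bn_0\cdot\bX_0(0))\,(\bn_1\cdot\bX_1(1))}{\det(\bn_0,\bn_1)}\,\Delta_\epsilon
\qquad\text{and}\qquad
-\,\epsilon\,\frac{\det(\bX_0',\bX_1')}{\omega^2}\,\Delta_\epsilon\,.$$
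Their product is $\epsilon\Delta_\epsilon^2$ times a number that does not depend on $\epsilon$. It cannot be positive for both signs.
\end{proof}

\subsection{A self-adjoint pencil}

We now recast \eqref{eq:bvp} in a form that remains regular at $\theta=0$ and $\theta=\pi$, the spectral parameter being $\varpi=\omega/\sin\theta$. We also introduce a parameter $s\in[0,1]$, and denote by $\MM_s$ the measure $\MM$ with $sM$ in place of $M$.

With $\zeta=(\alpha_0,\alpha_1,\varphi_1,\varphi_2)$ in the real Hilbert space $\R^2\times L^2(0,1;\R^2)^2$ we associate the measures
\begin{align*}
\mathbf F_0&=(sM)^{1/2}\varphi_1\,\dif\xi-\alpha_0\bn_0\,\delta_0\,,\\
\mathbf F_1&=(sM)^{1/2}(\varphi_1\cos\theta+\varphi_2\sin\theta)\,\dif\xi-\alpha_1\bn_1\,\delta_1\,,
\end{align*}
and the quadratic forms
$$\EE=\|\varphi_1\|^2+\|\varphi_2\|^2-\alpha_0^2-\alpha_1^2\,,\qquad
\VV=2\iint(\xi-\tilde\xi)_+\ \dif\mathbf F_1(\xi)\cdot\bJ\,\dif\mathbf F_0(\tilde\xi)\,,$$
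$$\FF=\EE-\varpi\VV\,.$$
We identify forms with self-adjoint operators. The operator $\FF$ is a compact perturbation of the identity. It is smooth in $(\varpi,\theta)$ and continuous in $s$.

To describe its kernel, define on $[0,1]$
$$\Phi(\xi)=-\varpi\int(\tilde\xi-\xi)_+\,\bJ\,\dif\mathbf F_1(\tilde\xi)\,,\qquad
\Psi(\xi)=\varpi\int(\xi-\tilde\xi)_+\,\bJ\,\dif\mathbf F_0(\tilde\xi)\,,$$
and $\bY_1=\Phi+\Psi\cos\theta$, $\bY_2=\Psi\sin\theta$. Then $\FF\zeta=0$ means that
\begin{equation}\label{eq:ker}
\varphi_j=(sM)^{1/2}\bY_j\,,\qquad\alpha_0=\bn_0\cdot\Phi(0)\,,\qquad\alpha_1=\bn_1\cdot\Psi(1)\,.
\end{equation}
In that case $\mathbf F_0$ equals $\MM_s\bY_1$ up to an atom at $1$, and $\mathbf F_1$ equals $\MM_s(\bY_1\cos\theta+\bY_2\sin\theta)$ up to an atom at $0$. These atoms do not affect $\Phi$ and $\Psi$ on $[0,1]$. Adding them, we extend $\Phi$ and $\Psi$ to $\R$ as solutions of
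\begin{equation}\label{eq:PhiPsi}
\left\{\begin{array}{ll}
\Phi''=-\varpi\,\bJ\MM_s(\bY_1\cos\theta+\bY_2\sin\theta)\,,&\quad\Phi=0\ \text{ for }\xi\geq1\,,\\[3pt]
\Psi''=\varpi\,\bJ\MM_s\bY_1\,,&\quad\Psi=0\ \text{ for }\xi\leq0\,.
\end{array}\right.
\end{equation}
Conversely, a solution of \eqref{eq:PhiPsi} gives an element of the kernel through \eqref{eq:ker}. For $\theta\in(0,\pi)$, system \eqref{eq:PhiPsi} is exactly \eqref{eq:bvp} for $\MM_s$ and $\omega=\varpi\sin\theta$. All this also holds for complex $\varpi$ after complexification. For real elements of the kernel,
\begin{equation}\label{eq:E}
\varpi\VV(\zeta)=\EE(\zeta)=\MM_s(\bY_1)+\MM_s(\bY_2)\,.
\end{equation}

\begin{lemma}\label{lem:nocrit}
Let $s\in(0,1]$, $\varpi>0$, $\theta\in[0,\pi]$ and $\zeta\in\ker\FF\setminus\{0\}$. Then $\partial_\varpi\FF(\zeta)$ and $\partial_\theta\FF(\zeta)$ are not both zero. If $\theta\in\{0,\pi\}$, then $\partial_\varpi\FF(\zeta)\neq0$.
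\end{lemma}

\begin{proof}
Let $\theta\in(0,\pi)$ and $m_{ij}=\MM_s(\bY_i,\bY_j)$. From $\varpi\VV=2\int\Psi\cdot\dif\mathbf F_1$ and \eqref{eq:ker} we obtain
$$\varpi\VV(\zeta)=2\,(m_{22}+m_{12}\cot\theta)\,,\qquad
\varpi\,\partial_\theta\VV(\zeta)=2\,(m_{22}\cot\theta-m_{12})\,.$$
In the second formula we have used that the atoms do not contribute to $\MM_s(\bY_2,\bY_2\cos\theta-\bY_1\sin\theta)$. If both quantities vanish, then $m_{12}=m_{22}=0$, and $m_{11}=0$ by \eqref{eq:E}. This contradicts Lemma~\ref{lem:key}.

If $\theta\in\{0,\pi\}$, then $\bY_2=0$ and $\bY_1''=0$ on $\R$. So $\bY_1$ is an affine map $\bX$, which is nonzero since $\zeta$ is, and $\Psi=\pm\bX$ on the right. By \eqref{eq:jump}, $\pm\Sb\bX=\varpi\,\mathbb M_s\bX$, where $\mathbb M_s$ is the matrix of $\MM_s$ on affine maps. The moments of $\MM_s$ satisfy \eqref{eq:pos}, and Lemma~\ref{lem:quartic} applies with $\ell=1$. Hence $\bX\cdot\Sb\bX\neq0$, and $\varpi\VV(\zeta)=\MM_s(\bX)\neq0$.
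\end{proof}

\subsection{Continuation with respect to the mass}

Let $\nu=\nu(\varpi,\theta,s)$ be the second lowest min-max value of $\FF$. It is a continuous function, equal to $-1$ at $\varpi=0$. Wherever $\nu<1$ it is an isolated eigenvalue of finite multiplicity.

\begin{lemma}\label{lem:compact}
For every $s_0>0$ there is $C$ such that $\nu<0$ whenever $s\in[s_0,1]$, $\theta\in[0,\pi]$ and $\varpi\in[0,1/C]\cup[C,\infty)$.
\end{lemma}

\begin{proof}
Only large values of $\varpi$ need an argument. Choose $\be\in\R^2$ with $\be\cdot\bJ\bn_0=\bn_1\cdot\bJ\be=1$, and scalar functions $\chi_0$, $\chi_1$ with $\int\xi\chi_0=\int(1-\xi)\chi_1=1$ and $\int(1-\xi)\chi_0=\int\xi\chi_1=0$. Consider the plane of those $\zeta$ for which
$$(sM)^{1/2}(\varphi_1+i\varphi_2)=-R\,(\alpha_1\chi_1+e^{i\theta}\alpha_0\chi_0)\,\be\,.$$
Since $\be\cdot\bJ\be=0$, on this plane
$$\tfrac12\VV=\alpha_0\alpha_1\,\bn_1\cdot\bJ\bn_0+R\,(\alpha_0^2+\alpha_1^2)\,.$$
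For a fixed large $R$ this is at least $\alpha_0^2+\alpha_1^2$, whereas $\EE\leq C(\alpha_0^2+\alpha_1^2)$. So $\FF$ is negative definite on the plane when $\varpi\geq C$.
\end{proof}

\begin{proposition}\label{prop:path}
For every $s\in[0,1]$, the set
$$O_s:=\{(\varpi,\theta)\in(0,\infty)\times[0,\pi]\,;\ \nu>0\}$$
contains a path joining the line $\theta=0$ to the line $\theta=\pi$.
\end{proposition}

\begin{proof}
For $s=0$ we have $\VV=2\alpha_0\alpha_1\,\bn_1\cdot\bJ\bn_0$ with $\bn_1\cdot\bJ\bn_0\neq0$, so that $\nu>0$ for all $\theta$ when $\varpi$ is large. The set of those $s$ for which a path exists is open. Let us show that it contains any of its limit points $s>0$. By Lemma~\ref{lem:compact}, paths associated with a sequence $s_n\to s$ stay in a compact set. A subsequence converges in the Hausdorff metric to a connected compact set $\mathcal C$. This set meets both lines and is contained in $K:=\{\nu(\cdot,\cdot,s)\geq0\}$.

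We claim that each point $Z\in\mathcal C$ has a relatively open neighborhood $N_Z$ such that $N_Z\cap O_s$ is connected, is dense in $N_Z\cap K$, and meets the boundary line if $Z$ lies on it. This is clear if $\nu(Z)>0$. If $\nu(Z)=0$, spectral projection shows that near $Z$ the function $\nu$ is the $j$-th eigenvalue, for a fixed $j$, of a smooth symmetric matrix. This matrix vanishes at $Z$, and its partial derivatives at $Z$ are the restrictions of $\partial_\varpi\FF$ and $\partial_\theta\FF$ to $\ker\FF$. By Lemma~\ref{lem:nocrit} these two forms have no common nontrivial zero. There are two cases.

\emph{Some combination of the two forms is positive definite.} This is automatic if the kernel has dimension one. It is also automatic in dimension at least three, by the theorem of Finsler and Calabi \cite{Calabi}: two real quadratic forms in three or more variables with no common nontrivial zero have a definite linear combination. On the boundary lines $\partial_\varpi\FF$ itself is definite, by Lemma~\ref{lem:nocrit}, and we use it or its opposite. Then $\nu$ is strictly increasing near $Z$ in the corresponding direction. Take for $N_Z$ a thin rectangle made of short segments in that direction, with $\nu<0$ at their initial points and $\nu>0$ at their end points. On each segment $\nu$ vanishes exactly once, and the claim follows.

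\emph{The kernel has dimension two and no combination is definite.} The pair of forms maps the unit circle of the kernel onto a possibly degenerate ellipse. This ellipse avoids the origin, but its convex hull contains it. So the origin is an interior point of the hull, and every nontrivial combination takes both signs. The matrix then has one positive and one negative eigenvalue in a punctured neighborhood of $Z$. If $\nu$ were the negative one, $Z$ would be isolated in $K$, which is impossible for a point of $\mathcal C$. Thus $O_s$ contains a punctured disk around $Z$, and the claim holds again.

To conclude, let $O(Z)$ be the component of $O_s$ containing $N_Z\cap O_s$. If $Z'\in\mathcal C\cap N_Z$, then $N_Z\cap N_{Z'}$ meets $O_s$ by density, so that $O(Z')=O(Z)$. As $\mathcal C$ is connected, $O(Z)$ does not depend on $Z$. This component meets both lines.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:string}]
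Take $s=1$ and fix $\theta\in(0,\pi)$. By Proposition~\ref{prop:path}, $\nu$ is positive for some $\varpi>0$. Hence there is $\varpi_1>0$ at which $\nu=0$, with $\nu>0$ immediately to the right. On the kernel at $\varpi_1$ we have $\partial_\varpi\FF=-\EE/\varpi_1$. If $\EE$ were positive definite there, $\nu$ would be negative immediately to the right. So this kernel contains some $\zeta_1\neq0$ with $\EE(\zeta_1)\leq0$.

Problem \eqref{eq:bvp} and the quantity \eqref{eq:E} are invariant under
$$(\bY_1,\bY_2,\omega,\theta)\mapsto(\bY_1,-\bY_2,-\omega,\pi-\theta)\,.$$
Applying the foregoing to $\pi-\theta$, we thus find for our $\theta$ a number $\varpi_2<0$ and a kernel element $\zeta_2\neq0$ with $\EE(\zeta_2)\leq0$.

Suppose that \eqref{eq:bvp} has a nontrivial solution with $\omega\notin\R$, and let $\zeta_3$ be the corresponding kernel element at $\varpi_3=\omega/\sin\theta$. The three vectors are eigenvectors of $\EE^{-1}\VV$ for distinct eigenvalues, and are thus independent. Since $\EE$ and $\VV$ are self-adjoint, they are pairwise orthogonal for the Hermitian form $\EE$, and $\EE(\zeta_3)=0$. So $\EE\leq0$ on a space of dimension three. But such a space contains a nonzero vector with $\alpha_0=\alpha_1=0$, on which $\EE>0$.
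\end{proof}

\section{Proof of stability/instability results}\label{s:proofs}

\subsection{The sufficient condition}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:crit}]
We assume that $\bM(\ell^2)\leq0$. By \eqref{eq:pos}, the vectors $\bn(v_2)$ and $\bn(v_3)$ are then independent.

For small $\rho,\epsilon>0$ we modify the data in \eqref{eq:sys} as follows. We restrict $m$ to $I_\rho=[v_2+\rho,v_3-\rho]$, and we replace $w_*$ by $w_*-2\epsilon$. We replace $w$ by $0$ on the left of $I_\rho$, by $w-\epsilon$ on $I_\rho$, and by $w_*-2\epsilon$ on the right. The measure in \eqref{eq:string} becomes
$$\MM=\mathbf 1_{I_\rho}M\,\dif v-\bn\otimes\bn\,\big(A\,\delta_{v_2+\rho}+B\,\delta_{v_3-\rho}\big)\,,$$
where $A=\epsilon-w(v_2+\rho)$ and $B=\epsilon+w(v_3-\rho)-w_*$ are positive. By \eqref{eq:parts}, as $\rho\to0$,
$$\int\ell^2\,\dif\MM\ \longrightarrow\ \bM(\ell^2)-\epsilon\sum_{j=2,3}\ell(v_j)^2\,\bn(v_j)\otimes\bn(v_j)\,,$$
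which is negative definite. We can thus choose $\rho_n,\epsilon_n\to0$ such that $\int\ell^2\dif\MM<0$ for every $n$. By Lemma~\ref{lem:G}, the associated functions $D_n$ converge to $D$ locally uniformly.

For fixed $n$, normalize $\ell$ by $\int_{I_\rho}\ell^{-2}\dif v=1$, and set $\dif\xi=\dif v/\ell^2$ and $\tilde\bY=\bY/\ell$. Then $\dif\tilde\bY/\dif\xi=\ell\bY'-\ell'\bY$, the differential of which is $z\bJ\ell^2\MM\tilde\bY$. We obtain a string on $[0,1]$ whose mass is the image of $\ell^2\MM$, with the same matching conditions at both ends. It satisfies Assumption~\ref{as:neg}. By Theorem~\ref{thm:string}, $D_n(z,\theta)\neq0$ for $\operatorname{Re}z\neq0$ and $\theta\in(0,\pi)$.

Given $\theta\in[0,\pi]$, take $\theta_n\in(0,\pi)$ tending to $\theta$. As $D(\cdot,\theta)$ is not identically zero, Hurwitz's theorem applied to $D_n(\cdot,\theta_n)$ shows that it has no zero outside $i\R$.
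\end{proof}

\subsection{Classification of nondegenerate waves}

We first recover the necessary condition of \cite{BNR2}. By Lemma~\ref{lem:G},
$$G(-z)^{-1}G(z)=I-z\,\Sb^{-1}\Hess+\mathcal O(z^2)\,.$$
Let $a\notin\R$ be an eigenvalue of $\Sb^{-1}\Hess$. Then $\operatorname{Re}(ae^{i\phi})$ changes sign at some $\phi\in(-\pi/2,\pi/2)$. Along the arc $z=\epsilon e^{i\phi}$, the matrix above has a continuous eigenvalue equal to $1-az+o(\epsilon)$, which crosses the unit circle when $\epsilon$ is small. Therefore
\begin{equation}\label{eq:whitham}
\text{spectral stability implies that all eigenvalues of $\Sb^{-1}\Hess$ are real.}
\end{equation}

\begin{lemma}\label{lem:normal}
Assume that $\Hess$ has signature $(2,2)$ and that $\Sb^{-1}\Hess$ has a real $\Sb$-orthogonal basis of eigenvectors. Then its eigenvalues are simple, two of them are negative and two are positive. Moreover, the signs of $\Hess$ on the eigenvectors and the matrices $\bH_\ell$ are as described in either {\rm(b)} or {\rm(c)} of Theorem~\ref{thm:class}.
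\end{lemma}

\begin{proof}
Given bases $(\ell_1,\ell_2)$ of scalar affine functions and $(\be_1,\be_2)$ of $\R^2$, write $\bX=\sum x_{ij}\ell_i\be_j$. Starting from the canonical bases, $\det(\bX,\bX')=\det(x_{ij})$. The linear maps that preserve the determinant of $2\times2$ matrices are generated by transposition and by changes of bases in the two factors. Transposition preserves up to sign each of the four matrices
$$\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\begin{pmatrix}0&1\\1&0\end{pmatrix},$$
which form an orthonormal basis for the determinant. We may thus choose the bases so that these matrices are the normalized eigenvectors, in any prescribed order within the first pair and within the second pair.

Let $\gamma_1,\dots,\gamma_4$ be the values of $\Hess$ on them. The eigenvalues are $-\frac12(\gamma_1,\gamma_2,-\gamma_3,-\gamma_4)$, and \eqref{eq:trace} reads $\gamma_1+\gamma_2=\gamma_3+\gamma_4$. In view of the signature we may therefore assume that $\gamma_1,\gamma_4>0>\gamma_2,\gamma_3$. Put
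$$r=\gamma_1+\gamma_3\,,\qquad r'=\gamma_2+\gamma_4\,,\qquad d=\gamma_1-\gamma_3=\gamma_4-\gamma_2>\max(|r|,|r'|)\,.$$
Then
\begin{equation}\label{eq:normal}
-8\,\bM\big(\alpha\ell_1^2+\beta\ell_2^2+2\gamma\,\ell_1\ell_2\big)=
\begin{pmatrix}\alpha r+\beta r'&2\gamma d\\2\gamma d&\alpha r'+\beta r\end{pmatrix}
\end{equation}
as a quadratic form in the basis $(\be_1,\be_2)$.

We now take for $(\alpha,\beta,\gamma)$ the coordinates of $\Pi$. Since $\Pi$ has two real roots, $\alpha\beta<\gamma^2$. By \eqref{eq:pos}, the matrix \eqref{eq:normal} is negative definite. Its determinant and its trace give
$$(\alpha^2+\beta^2)\,rr'>4\gamma^2d^2-\alpha\beta\,(r^2+r'^2)\geq0\,,\qquad(\alpha+\beta)(r+r')<0\,.$$
So $r$ and $r'$ are nonzero and have the same sign. As $|r|/2$ is the gap between the two negative eigenvalues and $|r'|/2$ the gap between the two positive ones, the eigenvalues are simple. The signs are $(+,-,-,+)$ if $r,r'>0$, and $(-,+,+,-)$ if $r,r'<0$.

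Observe finally that $\beta$ has the sign of $\Pi$ at the root of $\ell_1$, and is negative if $\ell_1$ is constant. The same holds for $\alpha$ and $\ell_2$. If $r,r'>0$, both $\bH_{\ell_1}$ and $\bH_{\ell_2}$ are positive definite, and one of $\alpha$, $\beta$ is negative. So one of $\ell_1$, $\ell_2$ does not vanish on $[v_2,v_3]$. If $r,r'<0$, both matrices are negative definite, and one of $\alpha$, $\beta$ is positive. So one of $\ell_1$, $\ell_2$ vanishes in $(v_2,v_3)$. In that case \eqref{eq:normal} also shows that every $\bH_\ell$ with $\ell\neq0$ has negative trace in the basis $(\be_1,\be_2)$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:crit}]
If $\bH_\ell$ is positive definite, $\Hess$ is positive definite on a plane, and by \eqref{eq:n2} its signature is $(2,2)$. By the first part and \eqref{eq:whitham}, the eigenvalues of $\Sb^{-1}\Hess$ are real. By Lemma~\ref{lem:quartic}, no eigenvector is isotropic. This excludes Jordan blocks, and provides an $\Sb$-orthogonal basis of eigenvectors. Lemma~\ref{lem:normal} shows that the eigenvalues are simple.
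\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
The first assertion is \eqref{eq:n2}. Part (a) follows from \eqref{eq:whitham} if there is a nonreal eigenvalue, from Theorem~\ref{thm:bmr} if $\negsign(\Hess)=3$, and from Appendix~\ref{app:four} if $\negsign(\Hess)=4$. Otherwise Lemma~\ref{lem:normal} applies, and Theorem~\ref{thm:crit} gives stability in case (b).
\end{proof}

\begin{remark}
Consider a continuous family of waves that starts in class (b), and along which the eigenvalues of $\Sb^{-1}\Hess$ remain simple. They remain real, $a_1<0<a_4$ by \eqref{eq:trace}, and the signs of $\Sb$ on the eigenvectors do not change. So $\Hess$ remains positive on the first and last eigenvectors, and by \eqref{eq:n2} it remains negative on the other two. By Lemma~\ref{lem:normal} and Theorem~\ref{thm:crit} the whole family is spectrally stable. In other words, no instability of any wavelength can appear before two characteristic speeds of the modulated equations have collided.
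\end{remark}

\subsection{Equations all of whose waves are stable}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Introduce
$$\Gamma:=\tau\,\bn\otimes\bn+2\ZZ\,\bt\otimes\bt=
\begin{pmatrix}\tau(v)&-cv-\lambda_2\\-cv-\lambda_2&2(\mu+\lambda_1v+f(v))\end{pmatrix}.$$
This matrix is positive definite on $(v_2,v_3)$, and $\det\Gamma=2\tau\ZZ=\tau\kappa p^2$. Write $\det\Gamma=\Pi R$, with $R$ smooth and positive on $[v_2,v_3]$. Then \eqref{eq:M} becomes
$$M=\frac{\Gamma}{W^2\,\Pi^{3/2}}\,,\qquad W:=R^{3/4}\,(\tau\kappa)^{-1/4}\,.$$
The function $-R$ is the second divided difference of $\det\Gamma$ at $(v_2,v_3,v)$, and $\det\Gamma-2\tau f$ is a polynomial of degree at most two. Hence
\begin{equation}\label{eq:R}
R(v)=\text{constant}-2\int_0^1\!\!\int_0^1t\,(\tau f)''\big(v_2+t(v_3-v_2)+ts(v-v_3)\big)\,\dif s\,\dif t\,,
\end{equation}
and $R$ is concave. So is $W$, as a weighted geometric mean of positive concave functions.

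Let $\ell$ and $\Gamma_0$ be the affine functions that agree with $W$ and $\Gamma$ at $v_2$ and $v_3$. Then $0<\ell\leq W$, and $\Gamma\leq\Gamma_0$ because $f$ is convex. Moreover $\fp\int\Gamma_0\,\Pi^{-3/2}\dif v=0$, since the integrand has a primitive equal to $\Pi^{-1/2}$ times an affine function. Proposition~\ref{prop:hess} thus gives
\begin{equation}\label{eq:Hl}
\bH_\ell=2\int_{v_2}^{v_3}\Big(\Gamma_0-\frac{\ell^2}{W^2}\,\Gamma\Big)\frac{\dif v}{\Pi^{3/2}}\,.
\end{equation}
This integral converges and its integrand is positive semidefinite, so that Theorem~\ref{thm:crit} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nls}]
Assume first that $\psi_0$ does not vanish. Here $\tau=v$, $\tau\kappa=1/4$ and $\tau f=v^{\sigma+2}/(\sigma+1)$. By \eqref{eq:R}, $R$ is concave and $R'<0$. So $W$ is strictly concave, $\ell<W$ inside the interval, and \eqref{eq:Hl} is positive definite. All the conclusions of Theorem~\ref{thm:crit} hold. Furthermore $v/W^2$ is strictly convex, and subtracting its chord as above shows that
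$$\partial_\mu^2\Theta=-2\,\fp\int_{v_2}^{v_3}\frac{v\,\dif v}{W^2\,\Pi^{3/2}}>0\,.$$
Orbital stability then follows from Theorem~\ref{thm:bmr}. A perturbation of $\psi_0$ can be written as $\psi_0\,(\tilde v/(2v)+i\tilde\phi)$. With $\tilde u=\tilde\phi_x$, a nontrivial Floquet solution of the linearization of \eqref{eq:nls} for $z\neq0$ gives one of \eqref{eq:spec}. This proves spectral stability.

If $\psi_0$ vanishes somewhere, we may assume by Galilean and phase invariance that $c=0$ and that $\psi_0$ is real, with a maximum of $|\psi_0|$ at $0$. Let $\psi_\epsilon$ solve the same profile equation with $\psi_\epsilon(0)=\psi_0(0)$ and $\psi_\epsilon'(0)=i\epsilon$. For small $\epsilon\neq0$ it does not vanish, since $\operatorname{Im}(\overline{\psi_\epsilon}\psi_\epsilon')$ is a nonzero constant. The maxima of $|\psi_0|$ being nondegenerate, $|\psi_\epsilon|$ is periodic, and both its period and the phase factor gained by $\psi_\epsilon$ over a period are continuous at $\epsilon=0$. So is the monodromy matrix of the linearized equation, once this phase factor is removed. For each multiplier of modulus one, its characteristic determinant is an entire function of $z$. It is not identically zero, because the linearized operator is a bounded perturbation of a skew-adjoint one. We conclude by Hurwitz's theorem.
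\end{proof}

\appendix
\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}
\setcounter{subsection}{0}
\renewcommand\thesubsection{\Alph{subsection}}

\subsection{Instability when the action Hessian is negative definite}\label{app:four}

We show that if $\negsign(\Hess)=4$, then \eqref{eq:spec} has a co-periodic solution with $z>0$. The argument is the classical variational one for Hamiltonian problems that split into two blocks, see \cite{LZ} and references therein. Here the splitting is given by parity. All functions are $\Xi$-periodic, and brackets denote the product of $L^2(0,\Xi)$.

For $\bX=(\dot\mu,\dot{\blambda},\dot c)$ such that $\bX\cdot\nabla\Xi=0$, the derivative $\bV_\bX$ of the profile is even and periodic. By the profile equation and \eqref{eq:action},
$$\LL\bV_\bX=-\dot{\blambda}-\dot c\,\bB\bU\,,\qquad\langle\LL\bV_\bX,\bV_\bX\rangle=-\bX\cdot\Hess\,\bX\,.$$
So $\LL$ is positive definite on the space of the $\bV_\bX$. As $\partial_\mu\Xi=\partial_\mu^2\Theta\neq0$, the pair $(\dot{\blambda},\dot c)$ is arbitrary. On the other hand, since $p$ changes sign, the ground state of $L$ is even and has a negative eigenvalue. By \eqref{eq:L}, $\LL$ thus has an even negative direction. Its $\LL$-orthogonal projection away from the $\bV_\bX$ is an even function $\bV$ such that
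$$\langle\LL\bV,\bV\rangle<0\,,\qquad\int_0^\Xi\bV\,\dif x=0\,,\qquad\langle\bB\bU,\bV\rangle=0\,.$$
Therefore $\bV=\bB\bW_x$ with $\bW$ odd and orthogonal to $\bU_x$.

On odd functions $\LL$ is nonnegative with kernel $\R\bU_x$, because $p>0$ on $(0,\Xi/2)$. So $\LL^{-1}$ is bounded and positive on odd functions orthogonal to $\bU_x$. Among such functions in $H^1\times H^2$, we minimize
$$\frac{\langle\LL\bB\bW_x,\bB\bW_x\rangle}{\langle\LL^{-1}\bW,\bW\rangle}\,.$$
By \eqref{eq:L} and interpolation, the numerator is at least $C^{-1}\|\bW\|_{H^1\times H^2}^2-C\|\bW\|_{L^2}^2$. By compactness, for every $\epsilon>0$,
$$\|\bW\|^2_{L^2}\leq\epsilon\|\bW\|_{H^1\times H^2}^2+C_\epsilon\langle\LL^{-1}\bW,\bW\rangle\,.$$
The infimum is thus finite and attained. It is negative, and we write it as $-z^2$ with $z>0$. The Euler--Lagrange equation reads $\bB\partial_x\LL\bB\bW_x=z^2\bV_o$, where $\bV_o\in\LL^{-1}\bW+\R\bU_x$. Then $\bV_o+z^{-1}\bB\bW_x$ is a nontrivial co-periodic solution of \eqref{eq:spec}.

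\subsection{An instability that the two classical tests do not detect}\label{app:ex}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
We take $\tau=1$, $c=1$, $\mu=\lambda_1=\lambda_2=0$ and $[v_2,v_3]=[0,2]$, so that $\bn(v)=(1,-v)$. Translating $v$, and adjusting the parameters, would give positive specific volumes.

We first consider in Lemma~\ref{lem:G} the singular data
$$w=-2\ \text{ on }(0,1)\,,\qquad w=98\ \text{ on }(1,2)\,,\qquad w_*=97\,,\qquad m=4\,\delta_0\,.$$
Then $\MM=\sum_{j=1}^4d_j\,\be_j\otimes\be_j\,\delta_{\xi_j}$, with
$$(\xi_j)=(0,0,1,2)\,,\qquad(\be_j)=(\bn(0),\bt,\bn(1),\bn(2))\,,\qquad(d_j)=(-2,4,100,-1)\,.$$
The numbers $\be_j\cdot\bX(\xi_j)$ are coordinates on affine maps. In these coordinates $\mathbb M$ is $\mathsf D=\operatorname{diag}(d_j)$, which has signature $(2,2)$. Set
$$\mathsf K:=\big((\xi_i-\xi_j)_+\,\be_i\cdot\bJ\be_j\big)_{i,j}=
\begin{pmatrix}0&0&0&0\\0&0&0&0\\1&1&0&0\\4&2&1&0\end{pmatrix}.$$
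By \eqref{eq:jump}, $\Sb^{-1}\mathbb M\bX$ is the affine map $v\mapsto\int(v-\tilde v)\,\bJ\,\dif\MM(\tilde v)\,\bX(\tilde v)$. So $\Sb^{-1}\mathbb M$ is represented by $(\mathsf K+\mathsf K^{\sf T})\mathsf D$. Its characteristic polynomial is
$$a^4-116\,a^2+3200\,,$$
which has four simple real roots.

For $\theta=\pi/2$, problem \eqref{eq:bvp}, posed on $[0,2]$, reduces to $\mathsf y_2=\omega\mathsf K\mathsf D\mathsf y_1$ and $\mathsf y_1=\omega\mathsf K^{\sf T}\mathsf D\mathsf y_2$, where $\mathsf y_i=(\be_j\cdot\bY_i(\xi_j))_j$. With $z=i\omega$, it has a nontrivial solution when
$$\det\big(I+z^2\,\mathsf K\mathsf D\mathsf K^{\sf T}\mathsf D\big)=(1+200z^2)(1-84z^2)$$
vanishes. Hence $D(\cdot,\pi/2)$, which is nonzero at $z=0$, vanishes at $z=1/\sqrt{84}$.

It remains to approximate these data by those of actual waves. Let $r_1$, $r_2$ be any smooth positive functions near $[0,2]$, and define
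$$\kappa=r_2^3/r_1\,,\qquad f=\tfrac12v^2+\tfrac12\,\Pi\,r_2/r_1\,.$$
Then $2\ZZ=\Pi r_2/r_1$, and the wave has $w'=r_1\Pi^{-3/2}$ and $\dif m=r_2\Pi^{-1/2}\dif v$. We can choose $r_2$ so that $m$ tends weakly to $4\delta_0$. By the choice of $r_1$ we can realize, with $w_*=97$, any smooth $w$ with $w'>0$ that equals $-\epsilon v^{-1/2}$ near $0$ and $97+\epsilon(2-v)^{-1/2}$ near $2$. As $\epsilon\to0$, such functions can be taken to converge in $L^1$ to the step function above.

By Lemma~\ref{lem:G}, along this sequence $\Hess\to-2\mathbb M$, and $\partial_\mu^2\Theta=-2w_*\neq0$. So the waves eventually satisfy the assumptions of Theorem~\ref{thm:class} and are not of type (a). By Hurwitz's theorem they have an antiperiodic eigenvalue $z$ close to $1/\sqrt{84}$, and they are thus of type (c).

To see that $z$ is real, note that $D(z,\pi/2)$ is, up to a constant factor, the determinant of the map that sends the left part of $\bY_1$ to its right part when $\bY_2$ vanishes on the left. For the singular data, solving \eqref{eq:string} from left to right shows that it is a polynomial of degree at most four in $z$: in the coordinates above, this map is $I+z^2\mathsf K^{\sf T}\mathsf D\mathsf K\mathsf D$ composed with the unipotent matrix $(I-z^2(\mathsf K\mathsf D)^2)^{-1}$. Its zero at $1/\sqrt{84}$ is therefore simple. As $D(\cdot,\pi/2)$ is real on the real axis, the nearby zero remains real.
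\end{proof}

\end{document}
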